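\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\scal}[1]{\langle #1 \rangle}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\On}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\El}{\mathrm{E}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Clifford systems and polynomial maps]{Clifford systems and polynomial representatives of stable homotopy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every element of odd order in the stable homotopy groups of spheres is represented by a real polynomial map between round spheres. This settles at all odd primes a problem going back to Baum, who represented the image of $J$ by quadratic maps. The main tool is a strong approximation theorem for polynomial rotations, obtained from Clifford systems.
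\end{abstract}

\maketitle

A map between unit spheres is called \emph{polynomial} if its components are restrictions of real polynomials. The squares of the components must add up to exactly $1$, so the Weierstrass theorem does not produce such maps, and it is an old problem to decide which homotopy classes contain one.

The first examples are the Hopf fibrations. In 1967 Baum \cite{Bau} used Clifford modules to represent the image of the stable $J$-homomorphism by quadratic maps. Wood \cite{Wo1} then proved that every polynomial map $\sphere^{n+k}\to\sphere^n$ is constant if one of the numbers $n+1,\ldots,n+k$ is a power of $2$. In particular there are only constant maps when $k\geq n$, and the problem is essentially a stable one: \emph{does every element of the stable stem $\pi_k^s$ have a polynomial representative $\sphere^{n+k}\to\sphere^n$ for some $n$?} Later work dealt with quadratic maps \cite{Yiu} and with self-maps \cite{Tur}, and found applications in dynamics and spectral geometry \cite{CL}. However, we know of no class of odd order outside the image of $J$ for which a polynomial representative has been found.

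More is known under weaker requirements. One may allow denominators without real zeros, which leads to the \emph{regular} maps of real algebraic geometry (cf.\ \cite{BK}). One may also allow complex coefficients, as Wood did in \cite{Wo2}. The complex problem is accessible to motivic homotopy theory, see the survey \cite{ABH} and the explicit maps in \cite{FH}. That theory produces actual morphisms into isotropic quadrics, but not into the real sphere, which is anisotropic.

In this paper we solve the real problem at all odd primes.

\begin{theorem}\label{T:main}
For every $k\geq1$ there is an infinite arithmetic progression of integers $n$ such that every element of odd order in $\pi_{n+k}(\sphere^n)=\pi_k^s$ is represented by a polynomial map $\sphere^{n+k}\to\sphere^n$.
\end{theorem}

By Wood's theorem the conclusion cannot hold for all large $n$, unless $\pi_k^s$ is a $2$-group. We do not settle the $2$-primary part of the problem.

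The representatives turn out to be abundant.

\begin{theorem}\label{T:dense}
The progression in Theorem \ref{T:main} can be chosen so that every continuous map $\sphere^{n+k}\to\sphere^n$ whose class has odd order is a uniform limit of polynomial maps $\sphere^{n+k}\to\sphere^n$.
\end{theorem}

\begin{example}
The first class of odd order outside the image of $J$ is $\beta_1\in\pi_{10}^s$, of order $3$. By Theorem \ref{T:main} it has polynomial representatives in infinitely many dimensions.
\end{example}

\begin{example}
Since $\pi_{13}^s=\ZZ/3$, there are infinitely many $n$ for which polynomial maps are dense among all continuous maps $\sphere^{n+13}\to\sphere^n$. For infinitely many other $n$ they are all constant.
\end{example}

We use Clifford systems, as in the work of Radeschi \cite{Rad}, which extends the construction of Ferus, Karcher and M\"unzner \cite{FKM}. There, the identity $\scal{Px,Qx}=\scal{P,Q}|x|^2$ allows one to make a construction on a disk of small dimension and lift it to a sphere of large dimension. Our construction resembles this one, with maps instead of foliations. We write down maps to a disk which depend on few functions, and lift them with a Clifford system to polynomial unit vectors. The reflections in these vectors generate a group large enough to remove the poles of a regular map. In the next statement, $2\delta(c)$ is the least dimension which carries a Clifford system $(P_0,\ldots,P_c)$.

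\begin{theorem}\label{T:poles}
Let $v:\RR^s\to\RR^c$ be a polynomial map, let $k\geq1$, and let $N_0$ be a positive multiple of $4\delta(c)$. There is a positive multiple $d$ of $N_0$ such that the following holds for all large $N\equiv N_0 \pmod d$. Regard $v$ as a map $\sphere^{N+k-1}\to\RR^N$, using the first $s$ coordinates of the source and the first $c$ coordinates of the target. Let $F:\sphere^{N+k-1}\to\sphere^{N-1}$ be a map such that:
\begin{enumerate}
\item $(1+|v|^2)^jF$ is polynomial for some $j$;
\item $\scal{F,v}=0$.
\end{enumerate}
Then the class $2^m[F]$ contains a polynomial map for every sufficiently large $m$.
\end{theorem}

We apply this with $v$ the imaginary part of a complex polynomial representative. The existence of complex representatives follows from known results in motivic homotopy theory, and we claim no novelty for it. What is new is the passage from $\CC$ to $\RR$. It is modelled on the strong approximation theorem of Eichler and Kneser for orthogonal groups over number fields \cite{Kne}.

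Section \ref{s:prelim} collects the results that we quote. In Section \ref{s:construction} we represent each class of odd order by a complex map whose imaginary part has few components. Section \ref{s:strong} contains the strong approximation theorem, and in Section \ref{s:poles} we prove Theorems \ref{T:poles} and \ref{T:main}. Theorem \ref{T:dense} is proved in Section \ref{s:dense}. Section \ref{s:remarks} comments on the scope of the method.

\section{Preliminaries}\label{s:prelim}

All algebras are commutative. For a real algebra $A$ and $z,z'\in A^N$ we write $\scal{z,z'}=\sum z_iz_i'$ and $|z|^2=\scal{z,z}$, and we denote by $\On_N(A)$ the isometry group of this bilinear form. We call $z$ a \emph{unit vector} if $|z|^2=1$. If $|z|^2$ is invertible, $\rho_z=1-2zz^T/|z|^2\in\On_N(A)$ is the reflection in $z$. The Hermitian norm on $\CC^l$ is written $\|\cdot\|$.

\subsection{Clifford systems}
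A Clifford system on $\RR^{2l}$ is a tuple $(P_0,\ldots,P_m)$ of pairwise anticommuting symmetric involutions. It exists exactly when $l$ is a multiple of a certain power of two $\delta(m)\geq m$, see \cite{FKM,Rad}. For $y\in\RR^m$ the operator $\sum_{i\geq1}y_iP_i$ takes the positive eigenspace of $P_0$ to the negative one. In orthonormal bases it is an $l\times l$ matrix $S(y)$, linear in $y$, with
\begin{equation}\label{E:clifford}
S(y)^TS(y)=S(y)S(y)^T=|y|^2\cdot\mathrm{Id}.
\end{equation}
This is a polynomial identity, so it holds for $y\in A^m$, where $A$ is any real algebra. It gives the following way of lifting maps from a disk to a sphere.

\begin{lem}\label{L:lift}
Let $\delta(m)$ divide $l$, and let $\varphi\in A^r$ and $a\in A^l$ satisfy
\[
1-|\varphi|^2=\sigma_1\sigma_2|a|^2,
\]
where $\sigma_1,\sigma_2$ are sums of at most $m$ squares in $A$. Then $(\varphi,Ma)\in A^{r+l}$ is a unit vector for some matrix $M$ over $A$.
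\end{lem}
\begin{proof}
Write $\sigma_i=|y^{(i)}|^2$ and take $M=S(y^{(1)})S(y^{(2)})$.
\end{proof}

\subsection{Sums of squares}
We use two cases of Schm\"udgen's theorem \cite{Sch}, and an elementary fact.
\begin{itemize}
\item[(S1)] If the real zero set of an ideal $I\subseteq\RR[x]$ is compact, every polynomial which is positive on it is a sum of squares modulo $I$.
\item[(S2)] A polynomial which is positive on the closed unit ball has the form $\sigma_0+\sigma_1\cdot(1-|x|^2)$, with $\sigma_0,\sigma_1$ sums of squares.
\item[(S3)] A polynomial in one variable $t$ which is nonnegative on $[0,\infty)$ has the form $f^2+tg^2$.
\end{itemize}
For (S3), note that the set of polynomials $f^2+tg^2$ is closed under products. It contains the squares, the factors $t+a$ with $a\geq0$, and the factors $t^2+at+b=(t-\sqrt b)^2+(a+2\sqrt b)t$ with $a^2\leq4b$.

\subsection{Eichler transformations}
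For $\xi,\eta\in A^N$ with $|\xi|^2=\scal{\xi,\eta}=0$, define $E(\xi,\eta)\in\On_N(A)$ by
\[
E(\xi,\eta)z=z+\scal{\eta,z}\xi-\scal{\xi,z}\eta-\tfrac12|\eta|^2\scal{\xi,z}\xi .
\]
For $\gamma\in\On_N(A)$, $\lambda\in A$ and a unit vector $e\perp\xi$, direct computation gives
\begin{gather}
E(\xi,\eta)E(\xi,\eta')=E(\xi,\eta+\eta'),\qquad \gamma E(\xi,\eta)\gamma^{-1}=E(\gamma\xi,\gamma\eta),\label{E:eichler}\\
\rho_{e+\lambda\xi}\,\rho_e=E(\xi,2\lambda e).\label{E:tworefl}
\end{gather}

\subsection{Motivic spheres}
Let $K$ be a field of characteristic zero, and let $S^{i,w}=S^{i-w}\wedge\mathbb G_m^{\wedge w}$. Consider the split quadrics
\[
Q_{2l-1}=\Big\{(p,q)\in\Af^l\times\Af^l\ \Big|\ \sum p_iq_i=1\Big\},\qquad Q_{2l-2}=Q_{2l-1}\cap\{p_1=q_1\},
\]
with base point $(e_1,e_1)$. Over $\CC$, the quadric $Q_n$ is isomorphic to $\{x\in\CC^{n+1}\mid |x|^2=1\}$, which deformation retracts onto $\sphere^n$ by normalizing the real part. Let $\El_l(A)$ be the group generated by the elementary $l\times l$ matrices over $A$. For $l\geq3$ the following hold.
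\begin{itemize}
\item[(M1)] There are $\Af^1$-equivalences $Q_{2l-1}\simeq\Af^l\setminus0\simeq S^{2l-1,l}$, the first given by $p$, and $Q_{2l-2}\simeq S^{2l-2,l-1}$ \cite{ADF}.
\item[(M2)] The space $S^{2l-2,l-1}$ is $\Af^1$-simply connected. The homotopy classes of its pointed self-maps form the Grothendieck--Witt ring $GW(K)$, compatibly with field extensions, and composition corresponds to the product. The sections of its $\Af^1$-homotopy sheaves over a connected smooth variety inject into those over the function field \cite{Mor}.
\item[(M3)] If $Z=\operatorname{Spec}A$ is a smooth affine variety, every $\Af^1$-homotopy class of maps $Z\to\Af^l\setminus0$ is represented by a unimodular vector $p\in A^l$. Two such vectors give the same class if and only if they lie in the same $\El_l(A)$-orbit (\cite[Section 4.2]{AHW} together with \cite[Theorem 2.1]{Fas}).
\end{itemize}

We also need the stable theory over $\CC$. Let $\one$ be the motivic sphere spectrum and $\MGL$ the algebraic cobordism spectrum. Let $B$ be the Betti realization, which takes them to the sphere spectrum and to $MU$.
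\begin{itemize}
\item[(M4)] Every element of $\pi_{k,w}\one$ comes from a map $S^{k+2j,w+j}\to S^{2j,j}$ of motivic spaces, for $j$ large \cite{Voe}.
\item[(M5)] In Morel's homotopy $t$-structure, connectivities add under smash products, and a $j$-connective spectrum has $\pi_{k,w}=0$ for $k-w<j$. The spectra $\one$ and $\MGL$ are connective, and the unit induces $(\one/\eta)_{\leq0}\simeq\MGL_{\leq0}$ \cite[Section 2 and Theorem 3.8]{Hoy}. Over $\CC$ one has $2\eta=0$ \cite{Mor}.
\item[(M6)] For a prime power $d$, the map $\pi_{i,w}(\MGL/d)\to\pi_i(MU/d)$ is bijective if $i\geq2w$, and its source vanishes if $i<2w$. This is the standard consequence of the theorem of Hopkins--Morel \cite{Hoy} and of $H^{*,*}(\CC;\ZZ/d)=\ZZ/d\,[\tau]$, cf.\ \cite{GWX}. Moreover, by the Thom isomorphism, $\MGL\wedge(\MGL/\one)$ is a sum of spectra $\Sigma^{2j,j}\MGL$.
\end{itemize}

\section{The construction}\label{s:construction}

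Fix $k\geq1$ and a class $\alpha\in\pi_k^s$ of odd order. We first represent $\alpha$ over $\CC$. The comparison of motivic and classical stems behind this is known in various completed forms \cite{GI,GWX}. We include the deduction because we need an uncompleted class.

\begin{prop}\label{P:complex}
For large $l$ and $s=2l+k$, there is $p\in\CC[x_1,\ldots,x_s]^l$ without zeros on the complex quadric $|x|^2=1$, such that $p/\|p\|:\sphere^{s-1}\to\sphere^{2l-1}$ represents $\pm\alpha$.
\end{prop}
\begin{proof}
Let $w=\lfloor k/2\rfloor$. By (M1) we have $Q_{s-1}\simeq S^{2l-1+k,\,l+w}$. By (M3) and (M4), it is therefore enough to show that $\alpha$ is in the image of $\pi_{k,w}\one\to\pi_k^s$. We may assume that $\alpha$ is killed by an odd prime power $d$.

For a motivic spectrum $X$, let $C(X)$ be the cofiber of the realization map from the mapping spectrum $\mathrm{map}(S^{0,w},X)$ to $B(X)$. The functor $C$ is exact and preserves sums. By (M6), $\pi_iC(\Sigma^{2j,j}\MGL/d)=0$ for $i\geq2w$ and all $j$.

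Let $I$ be the fiber of $\one\to\MGL$, and let $I^m$ be its $m$-th smash power. Since $\MGL\wedge I^m$ is a sum of spectra $\Sigma^{2j-m,j}\MGL$, we get $\pi_{k+1}C(\MGL\wedge I^m/d)=0$. Hence all the maps
\begin{equation}\label{E:tower}
\pi_{k+1}C(I^{m+1}/d)\longrightarrow\pi_{k+1}C(I^m/d),\qquad m\geq0,
\end{equation}
are surjective. The spectrum $B(I^m)$ has no homotopy below degree $m$, so $\pi_{k+1}C(I^m/d)\cong\pi_{k,w}(I^m/d)$ for $m\geq k+2$.

By (M5), $I$ is connective, and after inverting $2$ the map $I\to\one$ factors through a $1$-connective spectrum. Thus $I^{2m}/d\to I^m/d$ factors through an $m$-connective spectrum, and for $m=k+2$ it is zero on $\pi_{k,w}$. Together with \eqref{E:tower}, this gives $\pi_{k+1}C(\one/d)=0$. So $\pi_{k+1,w}(\one/d)$ surjects onto $\pi_{k+1}B(\one/d)$. As $\alpha$ is the Bockstein of an element of the last group, the claim follows.
\end{proof}

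We fix such a $p$ with $2l\geq k+3$, so that $\pi_{s-1}(\sphere^{2l-1})$ is stable, and write $T=|x|^2$.

\begin{lem}\label{L:outside}
After adding to $p$ a multiple of $T-1$, we may assume that $p$ has no zeros $x\in\RR^s$ with $T\geq1$.
\end{lem}
\begin{proof}
We first build a model near infinity. Write $x=(\zeta,z)\in\CC\times\RR^{s-2}$ and $\nu=\|\zeta\|^4+|z|^2$. The map $\Phi(x)=(\zeta^2,z)/\sqrt\nu$ from $\RR^s\setminus0$ to $\sphere^{s-1}$ has degree $2$. Since $\alpha$ is divisible by $2$, the restriction of $p/\|p\|$ to $\sphere^{s-1}$ is homotopic to $f\circ\Phi$ for some $f:\sphere^{s-1}\to\sphere^{2l-1}$. We may take $f$ constant on the subsphere $\zeta=0$.

The map $(\zeta,z)\mapsto\|\zeta\|(\zeta,z)$ collapses this subsphere and makes no other identifications on $\sphere^{s-1}$. Its composition with $\Phi$ is the rational map $\Psi=\|\zeta\|^2(\zeta^2,z)/\nu$, which has compact image. Hence $f\circ\Phi$ is a continuous function of $\Psi$. Approximate this function within $1/2$ by a polynomial, and multiply by a power of $\nu$. We obtain $p_\infty\in\CC[x]^l$ which is bounded away from $0$ on $\{T\geq1\}\subset\RR^s$, and is homotopic to $p$ as a map $\sphere^{s-1}\to\CC^l\setminus0$.

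Choose a continuous map $f_1:\{1\leq T\leq9\}\to\CC^l\setminus0$ equal to $p$ near $T=1$ and to $p_\infty$ for $T\geq4$. Approximating $(f_1-p)/(T-1)$, we find a polynomial $p_1\equiv p$ modulo $T-1$ with $\|p_1-f_1\|<\frac12\min\|f_1\|$ on this shell. Consider
\[
p_1+(T-1)(T/5)^jp_\infty
\]
for $j$ large. On $1\leq T\leq4$ the second term is uniformly small. On $4\leq T\leq9$ it is a positive multiple of $f_1$. On $T\geq9$ its norm exceeds $\|p_1\|$, because $T/5\geq T^{1/4}$ there. In each case the sum is nonzero.
\end{proof}

We now suspend with a Clifford system. The point is that the imaginary part stays fixed while the dimension grows.

\begin{prop}\label{P:short}
There are integers $c,d_\alpha\geq1$ and a polynomial map $v:\RR^{c+k}\to\RR^c$ with the following property. For every multiple $N>c$ of $d_\alpha$ there is a polynomial map $u:\sphere^{N+k-1}\to\RR^N$ such that
\[
|u|^2=1+|v|^2,\qquad \scal{u,v}=0,
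\]
and $u/|u|$ represents $\pm\alpha$. Here $v$ is regarded as a map to $\RR^N$, as in Theorem \ref{T:poles}.
\end{prop}
\begin{proof}
Let $I$ be the intersection of $\RR[x]$ with the ideal of $\CC[x]$ generated by the entries of $p$. Its complex zero set is the union of $\{p=0\}$ and its conjugate, so $1-T$ is invertible modulo $I$. By Lemma \ref{L:outside}, the real zero set of $I$ is a compact subset of $\{T<1\}$. Applying (S1) to $(1-T)^{-1}-\varepsilon$, with $\varepsilon>0$ small, we find $r\in\RR[x]^m$ with $r_1=\sqrt\varepsilon$ such that $\sigma=|r|^2$ satisfies
\[
1-(1-T)\sigma=\sum p_iq_i
\]
for some $q\in\CC[x]^l$. Put $g=\big(\frac{p+q}2,\frac{p-q}{2i}\big)\in\CC[x]^{2l}$. Then $|g|^2=1-(1-T)\sigma$. On $\sphere^{s-1}$ the map $g$ takes values in the complex quadric, and the normalization of $\operatorname{Re}g$ represents $\pm\alpha$.

Let $d_\alpha=2\delta(m)$, and fix a multiple $c>2l$ of $d_\alpha$. Let $J$ be an orthogonal complex structure on $\RR^{c-2l}$. The complex matrix $M=\frac{\sigma+1}2+i\frac{\sigma-1}2J$ satisfies $M^TM=\sigma\cdot\mathrm{Id}$. On the unit sphere of $\RR^s\times\RR^{c-2l}\times\RR^{N-c}=\RR^{N+k}$ define real polynomial maps $u,v$ by
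\[
(u+iv)(x,b,a)=\big(g(x),\,M(x)b,\,S(r(x))a\big).
\]
By \eqref{E:clifford} we have $|u+iv|^2=1-(1-T)\sigma+\sigma(|b|^2+|a|^2)=1$, which gives the two identities. The last block is real. Thus $v$ takes values in $\RR^c$, is a function of $(x,b)\in\RR^{c+k}$, and does not depend on $N$.

Finally, $u=(\operatorname{Re}g,\frac{\sigma+1}2b,S(r)a)$. Deform linearly $\operatorname{Re}g(x)$ to $|x|\operatorname{Re}g(x/|x|)$, the factor $\frac{\sigma+1}2$ to $1$, and $r$ to $(1,0,\ldots,0)$. Since $r_1>0$, the last two blocks vanish only where $b=0$ and $a=0$. There the first block is fixed and nonzero. Hence $u/|u|$ is homotopic, up to an orthogonal map, to an iterated suspension of the normalization of $\operatorname{Re}g|_{\sphere^{s-1}}$.
\end{proof}

\section{Strong approximation for polynomial rotations}\label{s:strong}

Let $v$, $k$ and $N_0$ be as in Theorem \ref{T:poles}. Let $R$ be the ring of polynomial functions on $\sphere^{N+k-1}$, and put
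\[
t=|v|^2,\qquad h=1+t.
\]
Let $\hat R$ be the $h$-adic completion of $R$, and let $\Lambda=\hat R[1/h]$. Since $R$ is a noetherian domain, $h$ is not a zero divisor in $\hat R$. The sets $h^m\hat R$ form a basis of neighbourhoods of $0$ for a ring topology on $\Lambda$, and $\On_N(\hat R)$ is an open subgroup of the topological group $\On_N(\Lambda)$. Let $G=\On_N(R[1/h])$, and let $\overline G$ be the closure of its image in $\On_N(\Lambda)$. It contains the constant group $\On(N)$.

The power series $\theta=\sqrt{1-h}=1-h/2-\cdots$ is a unit of $\hat R$, and
\[
y=v/\theta\in\hat R^c\qquad\text{satisfies}\qquad |y|^2=-1 .
\]
A \emph{frame} is a triple $(f,A,e)$, where $f,e\in\RR^N$ are unit vectors, $A:\RR^c\to\RR^N$ is a linear isometric embedding, and $f$, $A(\RR^c)$, $e$ are mutually orthogonal. It determines an isotropic vector $\xi=f+Ay$. Define
\[
\mathcal L=\{\lambda\in\Lambda\mid E(\xi,\tau\lambda e)\in\overline G\ \text{ for all }\tau\in\RR\}.
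\]
By \eqref{E:eichler} this is a closed real subspace of $\Lambda$. It does not depend on the frame, because $\On(N)$ acts transitively on frames. The goal of this section is the following result.

\begin{prop}\label{P:strong}
There is a positive multiple $d$ of $N_0$ such that $\mathcal L=\Lambda$ for all large $N\equiv N_0\pmod d$.
\end{prop}

We begin by bounding $t$ with a number of squares which exceeds $N$ by a constant.

\begin{lem}\label{L:bound}
There are constants $C>0$ and $L\geq0$, independent of $N$, with the following property. For $N$ large and each coordinate function $x_i$, there is $q\in R^{N+L}$ with $|q|^2=C-t$ which has $1$ and $x_i$ among its entries.
\end{lem}
\begin{proof}
Let $x'$ be a list of $s+1$ coordinates which begins with $x_1,\ldots,x_s$ and contains $x_i$. By (S2), for $C$ large there is an identity
\[
C-|v|^2-1-|x'|^2=|r(x')|^2+|r'(x')|^2\,(1-|x'|^2),
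\]
in which the polynomial maps $r,r'$ depend on neither $N$ nor $i$. Let $m$ be the number of entries of $r'$. Let $x''$ consist of the remaining coordinates, followed by fewer than $\delta(m)$ zeros so that its length is a multiple of $\delta(m)$. Take $q=(1,x',r,S(r')x'')$, followed by zeros if necessary.
\end{proof}

Put $\mu=(c+1)+(N_0+L)(c+2)$ and $d=N_0\,\delta(\mu)$. From now on $N=N_0+N'$, where $N'$ is a large multiple of $d$. Note that $N_0\geq c+2$.

\begin{lem}\label{L:seed}
If $q$ is as in Lemma \ref{L:bound}, then $\theta q_iq_j\in\mathcal L$ for all $i,j$.
\end{lem}
\begin{proof}
Choose any orthogonal splitting $\RR^{N+L}=\RR^{N_0+L}\oplus\RR^{N'}$, and write $q=(b,a)$ accordingly. Put
\[
\kappa=|a|^2=C-t-|b|^2 .
\]
The orthogonal projections of rank $N'$ span the symmetric matrices of size $N+L$. So it is enough to prove that $\theta\kappa\in\mathcal L$.

Take a frame $(f,A,e)$ inside $\RR^{N_0}\subset\RR^N$, and fix $m\geq1$. Let $\theta_m$ be the truncation of the series $\theta$ modulo $h^{2m}$, viewed as a polynomial in $t$. Since $\theta^2=-t$, we have
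\[
\Theta:=\theta_m^2+t=h^{2m}\sigma_1(t),
\]
where the polynomial $\sigma_1$ is nonnegative on $[0,\infty)$. For $\varepsilon>0$ define
\[
\varphi=(1-\varepsilon\kappa\Theta)\,e+\varepsilon\kappa\,(\theta_mf+Av)\in R^{N_0}.
\]
As $|\theta_mf+Av|^2=\Theta$, we find
\[
1-|\varphi|^2=\varepsilon\kappa\Theta\big(2-\varepsilon\kappa(1+\Theta)\big)=\sigma_1\sigma_2\,\big|\sqrt\varepsilon\,h^ma\big|^2,
\]
where
\[
\sigma_2=\big[2-\varepsilon(C-t)(1+\Theta)\big]+\varepsilon|b|^2\big(1+\theta_m^2+|v|^2\big).
\]
The bracket is a polynomial in $t$. It is at least $2$ for $t\geq C$, and it is nonnegative on $[0,C]$ when $\varepsilon$ is small. By (S3), the bracket and $\sigma_1$ are each a sum of $c+1$ squares in $R$. Therefore $\sigma_2$ is a sum of $\mu$ squares. This bound does not depend on $m$.

Lemma \ref{L:lift} now gives a unit vector $z=(\varphi,\sqrt\varepsilon\,h^mMa)\in R^N$, and
\[
z\equiv e+\varepsilon\kappa\theta\,\xi\pmod{h^m\hat R}.
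\]
By \eqref{E:tworefl}, the polynomial rotation $\rho_z\rho_e\in\On_N(R)$ is congruent to $E(\xi,2\varepsilon\kappa\theta e)$ modulo $h^m$. Given $\tau>0$, take $\varepsilon=\tau/(2j)$ with $j$ a large integer. Then $(\rho_z\rho_e)^j$ is congruent to $E(\xi,\tau\kappa\theta e)$ modulo $h^m$. Since $m$ was arbitrary, this transformation and its inverse lie in $\overline G$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:strong}]
Choose frames $(f,A,e)$ and $(f',A',e)$ such that $f$ and $A(\RR^c)$ are orthogonal to $f'$ and $A'(\RR^c)$. Put $\xi=f+Ay$ and $\xi'_\pm=f'\pm A'y$.

1) \emph{$\mathcal L$ is closed under products.} Let $\lambda,\lambda'\in\mathcal L$. The element $E(\xi'_\pm,\lambda'e)\in\overline G$ fixes $\xi$ and sends $e$ to $e+\lambda'\xi'_\pm$. Conjugating $E(\xi,\tau\lambda e)$ by it and using \eqref{E:eichler}, we get $E(\xi,\tau\lambda\lambda'\xi'_\pm)\in\overline G$. The product over the two signs is $E(\xi,2\tau\lambda\lambda'f')$. Since $(f,A,f')$ is a frame, $\lambda\lambda'\in\mathcal L$.

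2) \emph{$\mathcal L$ contains $\hat R$.} By Lemmas \ref{L:bound} and \ref{L:seed}, it contains $\theta$ and every $\theta x_i$. Hence it contains $1-(1-\theta^2)^m=1-h^m$, and in the limit it contains $1$. It then contains $h=1-\theta^2$ and all power series in $h$, in particular $\theta^{-1}$. So it contains all the $x_i$, and these generate a dense subalgebra of $\hat R$.

3) \emph{$\mathcal L$ contains $1/h$.} The vectors $e\pm A'v$ have squared length $h$, so their reflections belong to $G$. They fix $\xi$ and send $e$ to $e-2(e\pm A'v)/h$. Conjugating $E(\xi,\tau e)$ by both and multiplying the results, we find $2-4/h\in\mathcal L$.
\end{proof}

\section{Removing the poles}\label{s:poles}

We keep the notation of Section \ref{s:strong}. Since $4\delta(c)$ divides $N$, we can write $N=2l$ with $l$ a multiple of $2\delta(c)$. Let $S(y)$, for $y\in\RR^c$, be an $l\times l$ matrix as in \eqref{E:clifford} which is block diagonal with blocks of size $\delta(c)$. There are at least two blocks. After multiplying the first block on the right by an orthogonal matrix, we may assume that the first row of $S(y)$ is $(y,0,\ldots,0)$.

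Now substitute $y=v/\theta$. For $z=(z',z'')\in\Lambda^l\oplus\Lambda^l$ put
\begin{equation}\label{E:split}
p=z''+S(y)z',\qquad q=z''-S(y)z'.
\end{equation}
Since $|y|^2=-1$, this is an invertible linear change of coordinates, and $|z|^2=\sum p_iq_i$. Moreover $p_1-q_1=2\scal{z,v}/\theta$. So the unit vectors of $\Lambda^N$ are the $\Lambda$-points of $Q_{2l-1}$, and those orthogonal to $v$ are the $\Lambda$-points of $Q_{2l-2}$. The constant vector $e=(0,e_1)$ corresponds to the base point. We embed $\El_l(\Lambda)$ in $\On_N(\Lambda)$ by letting $\gamma$ act as $(p,q)\mapsto(\gamma p,(\gamma^T)^{-1}q)$.

Since $h$ has no real zeros, the elements of $G$ are continuous maps $\sphere^{N+k-1}\to\On(N)$. Let $G_0$ be the subgroup of those homotopic to the constant map $\mathrm{Id}$.

\begin{prop}\label{P:elementary}
The closure of the image of $G_0$ in $\On_N(\Lambda)$ contains $\El_l(\Lambda)$.
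\end{prop}
\begin{proof}
Write $z=\sum(p_i\xi_i+q_i\xi_i^*)$. By \eqref{E:split},
\[
2\xi_i=(-S(y)^Te_i,\,e_i),\qquad 2\xi_i^*=(S(y)^Te_i,\,e_i).
\]
By \eqref{E:clifford}, the vector $2\xi_i$ has the form $f+Ay$ of Section \ref{s:strong}. The elementary matrix with entry $\lambda$ in position $(i,j)$ acts as $E(2\xi_i,\lambda\xi_j^*)$.

If $i$ and $j$ belong to different blocks, then $\xi_j^*$ is a $\Lambda$-linear combination of constant unit vectors orthogonal to $f$ and $A(\RR^c)$. So this element lies in $\overline G$, by Proposition \ref{P:strong} and \eqref{E:eichler}. The other elementary matrices are commutators of these. Hence $\El_l(\Lambda)\subseteq\overline G$.

The group $\El_l(\Lambda)$ is perfect, so it also lies in the closure of the second derived subgroup $G''$. The elements of $G'$ take values in $\SO(N)$, and $\pi_{N+k-1}(\SO(N))$ is abelian. Therefore $G''\subseteq G_0$.
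\end{proof}

Consider now the quadratic map
\[
D(z)=2\scal{z,e}z-e .
\]
It preserves unit vectors, fixes $e$, and satisfies $D(-z)=D(z)$. On an odd dimensional sphere it has degree $2$, and on an even dimensional sphere it has degree $0$. We use the second fact on the equator orthogonal to $v$.

\begin{prop}\label{P:null}
For $m$ large and every unit vector $z\in\Lambda^N$ orthogonal to $v$, the vector $D^m(z)$ lies in the orbit $\El_l(\Lambda)\cdot e$.
\end{prop}
\begin{proof}
In the coordinates \eqref{E:split}, $D$ restricts to the map $(p,q)\mapsto2p_1(p,q)-(e_1,e_1)$. This is a pointed self-map of $Q=Q_{2l-2}$, defined over $\RR$. By (M1) and (M2) it has a class in $GW(\RR)$. The rank of this class is the degree of $D$ on $Q(\CC)\simeq\sphere^{2l-2}$, which is $0$. So the class is an integer multiple of $\scal1-\scal{-1}$.

Let $Y\subset\Af^c$ be the smooth irreducible $\RR$-variety $|y|^2=-1$, and let $K$ be its function field. By \eqref{E:clifford}, the forms $\delta(c)\scal1$ and $\delta(c)\scal{-1}$ are isometric over $K$. Writing $\delta(c)=2^{j-1}$, we get
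\[
(\scal1-\scal{-1})^j=2^{j-1}(\scal1-\scal{-1})=0\quad\text{in }GW(K).
\]
So $\psi=D^j$ is null-homotopic over every field containing $K$.

Let $Z=Y\times Q$. The function field of every connected \'etale $Z$-scheme contains $K$. By the injectivity in (M2), $\psi$ therefore acts as zero on the restriction of each homotopy sheaf $\pi_i=\pi_i^{\Af^1}(Q)$ to the small Nisnevich site of $Z$.

Let $Q\scal i$ be the $(i-1)$-connected cover of the motivic space $Q$, so that $Q\scal2=Q$. The fiber sequences
\[
Q\scal{i+1}\longrightarrow Q\scal i\longrightarrow K(\pi_i,i)
\]
are natural for the pointed map $\psi$. If a map $f:Z\to Q$ lifts to $Q\scal i$, the obstruction to lifting it further lies in $H^i_{\mathrm{Nis}}(Z,\pi_i)$, on which $\psi$ acts as zero. Hence $\psi\circ f$ lifts to $Q\scal{i+1}$. A map from $Z$ to $Q\scal i$ is null-homotopic when $i>\dim Z$. Starting from the projection $\mathrm{pr}:Z\to Q$, we conclude that $D^m\circ\mathrm{pr}$ is null-homotopic for all large $m$.

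By (M3), the $p$-component of $D^m\circ\mathrm{pr}$ lies in the elementary orbit of $e_1$ over $\mathcal O(Z)$. The pair $(y,z)$ defines a homomorphism $\mathcal O(Z)\to\Lambda$. So an element of $\El_l(\Lambda)$ takes $D^m(z)$ to a unit vector with coordinates $(e_1,q)$, and then $q_1=1$. The matrix $1+e_1(q-e_1)^T\in\El_l(\Lambda)$ takes this vector to $(e_1,e_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:poles}]
Take $d$ as in Proposition \ref{P:strong}. The map $F$ is a unit vector in $R[1/h]^N$ orthogonal to $v$. Let $m$ be large and $F_m=D^m(F)\in R[1/h]^N$. Since $N$ is even and large, we are in the stable range and $[F_m]=2^m[F]$.

By Proposition \ref{P:null}, we have $F_m=\gamma e$ in $\Lambda^N$ for some $\gamma\in\El_l(\Lambda)$. The set $\On_N(\hat R)\gamma^{-1}$ is an open neighbourhood of $\gamma^{-1}$. By Proposition \ref{P:elementary}, it contains the image of some $\Gamma\in G_0$. Then $\Gamma F_m$ is a unit vector in $R[1/h]^N$, and its image $\Gamma\gamma e$ in $\Lambda^N$ has entries in $\hat R$.

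An element $f/h^j$ of $R[1/h]$ whose image lies in $\hat R$ belongs to $R$, because $R/h^jR=\hat R/h^j\hat R$. Thus $\Gamma F_m$ is a polynomial map $\sphere^{N+k-1}\to\sphere^{N-1}$. It is homotopic to $F_m$ because $\Gamma\in G_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
For each of the finitely many $\alpha\in\pi_k^s$ of odd order, Proposition \ref{P:short} provides $c_\alpha$, $d_\alpha$ and $v_\alpha$. Let $N_0$ be a common multiple of all the $d_\alpha$ and $4\delta(c_\alpha)$. Let $d$ be a common multiple of the numbers given by Theorem \ref{T:poles} for the maps $v_\alpha$. Take $N\equiv N_0\pmod d$ large, and put $n=N-1$.

Given $\alpha$, let $v=v_\alpha$ and let $u$ be as in Proposition \ref{P:short}. The map
\[
F=D\Big(\frac u{|u|}\Big)=\frac{2\scal{u,e}\,u}{1+|v|^2}-e
\]
satisfies the hypotheses of Theorem \ref{T:poles} and represents $\pm2\alpha$. So $\pm2^{m+1}\alpha$ has a polynomial representative for all large $m$. Choose $m$ with $2^{m+1}\alpha=\alpha$, and correct the sign by a reflection of the source.
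\end{proof}

\section{Uniform approximation}\label{s:dense}

For regular maps into spheres, Bochnak and Kucharz \cite{BK} showed that approximability depends only on the homotopy class. We prove the polynomial analogue in the dimensions at hand. The argument follows the proof that polynomial loops are dense in a loop group \cite[Section 3.5]{PS}.

\begin{prop}\label{P:oka}
Let $N=N_0+N'$, where $N_0\geq2$ and $N'$ is a positive multiple of $\delta(N_0+k+1)$. If a continuous map $\sphere^{N+k-1}\to\sphere^{N-1}$ is homotopic to a polynomial map, then it is a uniform limit of polynomial maps.
\end{prop}
\begin{proof}
Let $X=\sphere^{N+k-1}$, and let $H$ be the uniform closure of the group of polynomial maps $X\to\On(N)$. Let $\mathfrak h$ be the set of continuous maps $\omega:X\to\mathfrak{so}(N)$ with $\exp(\tau\omega)\in H$ for all $\tau\in\RR$. By the Trotter and commutator formulas, $\mathfrak h$ is a closed Lie algebra. It is invariant under conjugation by $\On(N)$. Therefore
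\[
\mathcal A=\{f\in C(X)\mid f\,e_i\wedge e_j\in\mathfrak h\}
\]
does not depend on $i\neq j$. Taking brackets shows that it is a closed subalgebra of $C(X)$, and it contains the constants.

Split the unit vector $q=(1,x)/\sqrt2\in\RR^{N+k+1}$ orthogonally as $(b,a)$, with $a\in\RR^{N'}$. The function $\varphi=2|a|^2-1$ satisfies $1-\varphi^2=4|b|^2|a|^2$. Lemma \ref{L:lift} gives a polynomial unit vector $z=(\varphi,Ma)$ with values in $\RR^{N'+1}\subseteq\RR^{N-1}$. The rotations $\exp(\tau\,z\wedge e_N)$ are polynomial, so $z\wedge e_N\in\mathfrak h$. Subtracting its conjugate by $\rho_{e_1}$, we get $\varphi\in\mathcal A$.

Varying the splitting, we see that $\mathcal A$ contains all the $q_iq_j$, hence all the coordinates $x_i$. By the Stone--Weierstrass theorem $\mathcal A=C(X)$. So $H$ contains $\exp\omega$ for every continuous $\omega:X\to\mathfrak{so}(N)$.

Finally, let $F_1$ be homotopic to a polynomial map $F_0$. Subdividing the homotopy, we can write $F_1=\gamma F_0$ with $\gamma$ a finite product of such exponentials. Approximating $\gamma$ by polynomial maps $X\to\On(N)$ proves the claim.
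\end{proof}

\begin{proof}[Proof of Theorem \ref{T:dense}]
In the proof of Theorem \ref{T:main}, take $d$ divisible also by $\delta(N_0+k+1)$, and apply Proposition \ref{P:oka}.
\end{proof}

\section{Scope of the construction}\label{s:remarks}

\subsection{The prime 2}
Propositions \ref{P:strong} and \ref{P:elementary} lose no factor of $2$. They remove the poles of any unit vector over $R[1/h]$ which lies in $\El_l(\Lambda)\cdot\hat R^N$, without changing its homotopy class. The factors of $2$ enter through Lemma \ref{L:outside} and through the map $D$, which we need in order to produce such a vector. For this reason our argument gives no information about classes of $2$-power order.

The loss has a classical counterpart. Passing from $u+iv$ to a real map amounts to combining a map symmetrically with its conjugate. Powers of $2$ also govern the degrees of symmetric maps $\sphere^n\times\sphere^n\to\sphere^n$ \cite{JTTW}.

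\subsection{Dimensions and degrees}
The progression in Theorem \ref{T:main} depends on the complex representatives of Proposition \ref{P:complex} and on the number of squares in (S1) and (S2). We obtain no estimate for its first term, nor for the algebraic degree of the resulting maps.

\begin{thebibliography}{JTTW}

\bibitem[ABH]{ABH} A. Asok, T. Bachmann and M. J. Hopkins, \emph{Algebraic vs.\ analytic: a survey}, arXiv:2607.26190.

\bibitem[ADF]{ADF} A. Asok, B. Doran and J. Fasel, \emph{Smooth models of motivic spheres and the clutching construction}, Int. Math. Res. Not. (2017), no. 6, 1890--1925.

\bibitem[AHW]{AHW} A. Asok, M. Hoyois and M. Wendt, \emph{Affine representability results in $\Af^1$-homotopy theory, II: Principal bundles and homogeneous spaces}, Geom. Topol. \textbf{22} (2018), 1181--1225.

\bibitem[Bau]{Bau} P. F. Baum, \emph{Quadratic maps and stable homotopy groups of spheres}, Illinois J. Math. \textbf{11} (1967), 586--595.

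\bibitem[BK]{BK} J. Bochnak and W. Kucharz, \emph{On approximation of maps into real algebraic homogeneous spaces}, J. Math. Pures Appl. \textbf{161} (2022), 111--134.

\bibitem[CL]{CL} M. Ceki\'c and T. Lefeuvre, \emph{Isospectral connections, ergodicity of frame flows, and polynomial maps between spheres}, arXiv:2209.11109.

\bibitem[Fas]{Fas} J. Fasel, \emph{Some remarks on orbit sets of unimodular rows}, Comment. Math. Helv. \textbf{86} (2011), 13--39.

\bibitem[FH]{FH} J. Fasel and W. Hornslien, \emph{Exotic Hopf maps, weight shifting and applications to vector bundles}, arXiv:2604.12541.

\bibitem[FKM]{FKM} D. Ferus, H. Karcher and H. F. M\"unzner, \emph{Cliffordalgebren und neue isoparametrische Hyperfl\"achen}, Math. Z. \textbf{177} (1981), 479--502.

\bibitem[GI]{GI} B. Gheorghe and D. C. Isaksen, \emph{The structure of motivic homotopy groups}, Bol. Soc. Mat. Mex. \textbf{23} (2017), 389--397.

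\bibitem[GWX]{GWX} B. Gheorghe, G. Wang and Z. Xu, \emph{The special fiber of the motivic deformation of the stable homotopy category is algebraic}, Acta Math. \textbf{226} (2021), 319--407.

\bibitem[Hoy]{Hoy} M. Hoyois, \emph{From algebraic cobordism to motivic cohomology}, J. Reine Angew. Math. \textbf{702} (2015), 173--226.

\bibitem[JTTW]{JTTW} I. M. James, E. Thomas, H. Toda and G. W. Whitehead, \emph{On the symmetric square of a sphere}, J. Math. Mech. \textbf{12} (1963), 771--776.

\bibitem[Kne]{Kne} M. Kneser, \emph{Strong approximation}, Proc. Sympos. Pure Math. \textbf{9}, Amer. Math. Soc., 1966, 187--196.

\bibitem[Mor]{Mor} F. Morel, \emph{$\Af^1$-algebraic topology over a field}, Lecture Notes in Math. 2052, Springer, 2012.

\bibitem[PS]{PS} A. Pressley and G. Segal, \emph{Loop groups}, Oxford University Press, 1986.

\bibitem[Rad]{Rad} M. Radeschi, \emph{Clifford algebras and new singular Riemannian foliations in spheres}, Geom. Funct. Anal. \textbf{24} (2014), 1660--1682.

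\bibitem[Sch]{Sch} K. Schm\"udgen, \emph{The $K$-moment problem for compact semi-algebraic sets}, Math. Ann. \textbf{289} (1991), 203--206.

\bibitem[Tur]{Tur} F.-J. Turiel, \emph{Polynomial maps and even dimensional spheres}, Proc. Amer. Math. Soc. \textbf{135} (2007), 2665--2667.

\bibitem[Voe]{Voe} V. Voevodsky, \emph{$\Af^1$-homotopy theory}, Doc. Math., Extra Vol. ICM I (1998), 579--604.

\bibitem[Wo1]{Wo1} R. Wood, \emph{Polynomial maps from spheres to spheres}, Invent. Math. \textbf{5} (1968), 163--168.

\bibitem[Wo2]{Wo2} R. Wood, \emph{Polynomial maps of affine quadrics}, Bull. London Math. Soc. \textbf{25} (1993), 491--497.

\bibitem[Yiu]{Yiu} P. Yiu, \emph{Quadratic forms between Euclidean spheres}, Manuscripta Math. \textbf{83} (1994), 171--181.

\end{thebibliography}

\end{document}
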